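\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{algorithm}{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}

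\title[Sharp asymptotics for the chemical distance]{Sharp asymptotics for the chemical distance in random interlacements at low intensity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rho_u$ be the time constant of the chemical distance in random interlacements on $\Z^d$ at intensity $u$. For every $d\ge4$ we prove that $u^{1/2}\rho_u$ tends to $\kappa_d$ times the Euclidean norm as $u\to0$, and we express $\kappa_d$ through the capacity and the graph distance of one random walk. This proves a conjecture of Hern\'andez-Torres, Procaccia and Rosenthal, and shows that no logarithmic factor appears in dimension four. We also find the next term. The relative correction is asymptotic to $\pi^2/(2\log^2N)$, where $N=u^{-(d-4)/2}$ for $d\ge5$ and $N=\log(1/u)$ for $d=4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Random interlacements, introduced by Sznitman \cite{Sz}, form a Poisson process of doubly infinite random walk trajectories on $\Z^d$, $d\ge3$, whose density is governed by a parameter $u>0$. The vertices and edges used by the trajectories form the interlacements graph $\cI^u$. This graph is connected for every $u>0$ \cite{PrT,RS}, and it becomes sparse as $u\to0$. We study its large-scale metric in that limit.

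The \textbf{chemical distance} $d_u$ is the graph distance of $\cI^u$. For $x\in\Z^d$ let $[x]_u$ be the vertex of $\cI^u$ nearest to $x$, with ties broken in a translation invariant way, and put $d_u(x,y)=d_u([x]_u,[y]_u)$. The \textbf{time constant} is
\begin{equation}\label{eq:rho}
\rho_u(x)=\lim_{k\to\infty}\frac{d_u(0,kx)}{k}=\inf_{k\ge1}\frac{\EE\, d_u(0,kx)}{k},\qquad x\in\Z^d .
\end{equation}
The limit exists almost surely and extends to a norm on $\R^d$; see \cite{CP,DRS} and \cite[Section 1]{HPR}.

Our results compare $\rho_u$ with the Euclidean norm $|\cdot|$. They involve two constants attached to a simple random walk $S$. Let $\cR_t=S[0,t]$ be its range, and let $D_t$ be the distance from $S_0$ to $S_t$ along the edges crossed up to time $t$. For $d\ge4$ there are $\alpha_d,\gamma_d\in(0,\infty)$ such that $\bE D_t\sim f(t)$ and $\bE\capa(\cR_t)\sim g(t)$, where
\begin{equation}\label{eq:fg}
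f(t)=\begin{cases}\alpha_4\,t/\sqrt{\log t},&d=4,\\ \alpha_d\,t,&d\ge5,\end{cases}
\qquad
g(t)=\begin{cases}\gamma_4\,t/\log t,&d=4,\\ \gamma_d\,t,&d\ge5,\end{cases}
\end{equation}
and $\gamma_4=\pi^2/8$. See \cite{Cr,JO} for $d\ge5$, and \cite{SW,ASS} for $d=4$. Define
\[
\kappa_d=\frac{\alpha_d}{2}\sqrt{\frac d{\gamma_d}},\qquad
N_u=\begin{cases}\log(1/u),&d=4,\\ u^{-(d-4)/2},&d\ge5,\end{cases}\qquad \ell_u=\log N_u .
\]

\begin{theorem}\label{thm:upper}
Let $d\ge4$. There exist $C<\infty$ and $u_*>0$, depending only on $d$, such that for all $u\in(0,u_*)$ and $x\in\R^d$,
\[
\rho_u(x)\le\frac{\kappa_d|x|}{\sqrt u}\Big(1+\frac{\pi^2}{2\ell_u^2}+C\,\frac{\log\ell_u}{\ell_u^3}\Big).
\]
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $d\ge4$. There exist $C<\infty$ and $u_*>0$, depending only on $d$, such that for all $u\in(0,u_*)$ and $x\in\R^d$,
\[
\rho_u(x)\ge\frac{\kappa_d|x|}{\sqrt u}\Big(1+\frac{\pi^2}{2\ell_u^2}-C\,\frac{\log\ell_u}{\ell_u^3}\Big).
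\]
\end{theorem}

Large balls for $d_u$ have the limit shape $\{x:\rho_u(x)\le1\}$, so the two theorems give the following.

\begin{corollary}\label{cor:main}
For every $d\ge4$ we have $\sqrt u\,\rho_u(x)\to\kappa_d|x|$ as $u\to0$, uniformly on the unit sphere. Hence the limit shape, dilated by $\kappa_du^{-1/2}$, converges to the Euclidean unit ball in the Hausdorff distance.
\end{corollary}

\begin{remark}
The formulas have a simple heuristic explanation. Over $t$ steps a trajectory meets about $ug(t)$ others, and each meeting offers two new directions of travel. So a ball of $\cI^u$ grows like a branching Brownian motion with growth rate $2ug(t)/t$ and variance $1/d$ per step. Its front advances by $2\sqrt{ug(t)/(dt)}$ per step, and a step costs $f(t)/t$ in chemical distance. The quotient is $\kappa_du^{-1/2}$. In dimension four the logarithms in $f$ and $g$ cancel exactly, and $\kappa_4=2\sqrt2\,\alpha_4/\pi$.

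The branching picture fails at high population density, because only about $N_u$ trajectories visit a ball whose radius is the distance between two branchings. Brunet and Derrida \cite{BD} predicted that such a cap on the population lowers the speed of a front by the fraction $\pi^2/(2\log^2N_u)$. This is the second term above.
\end{remark}

\v Cern\'y and Popov \cite{CP} asked whether the limit shape becomes Euclidean as $u\to0$. They worked with the subgraph of $\Z^d$ induced by the visited vertices; we use the traversed edges, as in \cite{HPR,HLPS}. For $d\ge5$, Hern\'andez-Torres, Procaccia and Rosenthal \cite{HPR} proved
\[
c\,u^{-1/2+\varepsilon}|x|\le\rho_u(x)\le Cu^{-1/2}|x|
\]
for every $\varepsilon>0$ and all small $u$. They conjectured the convergence in Corollary~\ref{cor:main}, and they expected the exponent $1/2$ to persist for $d=4$. Recently Hern\'andez-Torres, Li, Procaccia and Shiraishi \cite{HLPS} showed for $d\ge5$ that $\rho_u/\rho_u(e_1)$ tends to the Euclidean norm at a polynomial rate, by a coupling with interlacements on a rotated lattice. They left open the order of $\rho_u(e_1)$ and the existence of its rescaled limit \cite[Open problem 1]{HLPS}, as well as isotropy for $d=3,4$ \cite[Open problem 3]{HLPS}.

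Corollary~\ref{cor:main} solves the first of these problems and the case $d=4$ of the second. Our proofs do not use the main results of \cite{HPR,HLPS}. We do not recover the polynomial rate for the ratio $\rho_u/\rho_u(e_1)$; Theorem~\ref{thm:lower} shows that $\sqrt u\,\rho_u$ itself converges much more slowly. For $d=4$ we rely on two estimates of Shiraishi and Watanabe \cite{SW}, stated in Theorem~\ref{thm:SW}.

\begin{remark}
We prove nothing about $d=3$, where isotropy remains open. There the analogue of $N_u$ is bounded, so no branching approximation is available, and a different power of $u$ is expected \cite{HPR}. Even the existence of a growth exponent for $\bE D_t$ is listed as open in \cite{HLPS}.
\end{remark}

The Brunet--Derrida correction was proved by B\'erard and Gou\'er\'e \cite{BG} for branching random walks with selection, and by Mueller, Mytnik and Quastel \cite{MMQ} for the noisy Fisher--KPP equation. From that subject we borrow the idea of confining particles to a moving strip of width about $\log N$ and weighting them by the principal eigenfunction of the strip; see also \cite{Ke,BBS}. A description of a time constant by the speed of a branching random walk appears, for spread-out cycles, in \cite{DK}.

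\subsection{Proof strategy}
We cut trajectories into blocks. A block is long enough for its capacity and its chemical length to be concentrated, and short enough that it rarely meets another trajectory.

\subsubsection{Theorem~\ref{thm:upper} (upper bound)}
We explore $\cI^u$ by a branching procedure directed at a distant target, keeping slightly fewer than $N_u$ trajectories at any time. The explored set is then almost invisible to a random walk, so the supply of new trajectories is barely reduced. A supermartingale shows that the procedure reaches the target with very high probability. A rough bound on $d_u$ and subadditivity complete the proof.

\subsubsection{Theorem~\ref{thm:lower} (lower bound)}
From any path in $\cI^u$ we extract an induced path in the intersection graph of the blocks. If an induced path uses a trajectory twice, then a full block lies between the two pieces used. As a result, the expected number of induced paths is at most what it would be for independent walks at a slightly larger intensity. A first moment computation with two barriers gives a sharp local bound, and a multi-scale renormalization carries it to all scales.

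\subsection{Organization of the paper}
Section~\ref{sec:back} fixes notation. Section~\ref{sec:rw} contains the estimates for a single walk and the choice of scales. Theorem~\ref{thm:upper} is proved in Section~\ref{sec:upper}. Section~\ref{sec:local} gives the local lower bound, from which Theorem~\ref{thm:lower} is derived in Section~\ref{sec:lower}.

\section{Background and notation}\label{sec:back}

\subsection{Conventions}
From now on $d\ge4$, and $u$ is smaller than a constant depending on $d$. We write $N=N_u$ and $\ell=\ell_u$. Every fixed power of $\ell$ is negligible compared with every positive power of $N$. The constants $c,C\in(0,\infty)$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $d$. We write $B(x,r)=\{y\in\Z^d:|y-x|\le r\}$ and $B(r)=B(0,r)$. A path is identified with its vertex set when we speak of its capacity, diameter or intersections. Distances \emph{inside} a path are measured along the edges that it crosses.

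\subsection{Random walk and capacity}
The facts in this subsection can be found in \cite{LL}. Under $\bP_x$ the simple random walk $S$ starts at $x$, and $\bP=\bP_0$. Its transition probabilities satisfy $p_t(x,y)\le Ct^{-d/2}e^{-c|x-y|^2/t}$ for $t\ge1$, and $G=\sum_{t\ge0}p_t$. For a finite set $K$, the equilibrium measure is $e_K(x)=\bP_x(S[1,\infty)\cap K=\emptyset)\mathbf 1_{x\in K}$, and $\capa(K)$ is its total mass. Capacity is monotone and subadditive, and $\capa(B(r))\asymp r^{d-2}$ for $r\ge1$. For every nonzero measure $\mu$ on $K$,
\begin{equation}\label{eq:var}
\capa(K)\ge\mu(K)^2\Big/\sum_{x,y}\mu(x)G(x,y)\mu(y).
\end{equation}
The denominator is called the energy of $\mu$. By the Markov property,
\begin{equation}\label{eq:last}
\bP_x(\text{the last visit to $K$ occurs at time $t$})=\sum_yp_t(x,y)e_K(y).
\end{equation}
Let $\Phi_t(x,K)=\bP_x(S[t,\infty)\cap K\ne\emptyset)$. Summing \eqref{eq:last} gives, for $t\ge1$,
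\begin{equation}\label{eq:Phi}
\Phi_t(x,K)\le C\capa(K)\big(\sqrt t+\dist(x,K)\big)^{2-d}.
\end{equation}

\subsection{Random interlacements}
A trajectory is a doubly infinite transient path modulo time shift. Random interlacements at level $u$ are a Poisson process of trajectories with intensity $u\nu$, where $\nu$ is the measure of \cite[Theorem 1.1]{Sz}. We write $\PP^u$ or $\PP$ for its law. Let $\cW_K$ be the set of trajectories that visit a finite set $K$. Then $\nu(\cW_K)=\capa(K)$, and we put $\nu_K=\nu(\,\cdot\cap\cW_K)/\capa(K)$. Under $\nu_K$, the first vertex visited in $K$ has law $e_K/\capa(K)$, and given the trajectory up to that visit, its continuation is a simple random walk.

The measure $\nu$ is invariant under time reversal. A trajectory in $\cW_K\cap\cW_A$ visits $A$ either no earlier than its first visit to $K$ or no later than its last one. Therefore
\begin{equation}\label{eq:two}
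\capa(K)+\capa(A)-\capa(K\cup A)=\nu(\cW_K\cap\cW_A)\le2\sum_xe_K(x)\Phi_0(x,A).
\end{equation}
We use the multivariate Mecke formula \cite[Theorem 4.4]{LP}, together with the identity
\begin{equation}\label{eq:occ}
\int\nu(dw)\sum_{t\in\Z}F\big((w_{t+s})_{s\ge0}\big)=\sum_{x\in\Z^d}\bE_xF(S),\qquad F\ge0,
\end{equation}
for which see, for example, \cite[(8)]{HLPS}. Finally, we need the decoupling inequality of Popov and Teixeira, in the form for edges given in \cite[Section 2.4]{HPR}.

\begin{thm}[{\cite[Theorem 1.1]{PT}}]\label{thm:PT}
Let $Q_1,Q_2$ be cubes of side length $r$ at distance $s>0$. For $i=1,2$, let $F_i$ be an increasing event determined by the edges of the interlacements graph in $Q_i$. Then, for all $u>0$ and $\varepsilon\in(0,1)$,
\[
\PP^u(F_1\cap F_2)\le\PP^{(1+\varepsilon)u}(F_1)\,\PP^{(1+\varepsilon)u}(F_2)+C(r+s)^d\exp(-c\varepsilon^2us^{d-2}).
\]
\end{thm}

\section{Estimates on the capacity and the graph distance of a random walk}\label{sec:rw}

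\subsection{Expected values}
We need \eqref{eq:fg} with a rate of convergence. In dimension four we use the following results.

\begin{thm}[{\cite[Theorem 1.1 and Corollary 2.2]{SW}}]\label{thm:SW}
Let $d=4$. There are $\alpha_4,c>0$ such that $\bE D_t=\alpha_4t(\log t)^{-1/2}(1+O((\log t)^{-c}))$. Moreover, for independent simple random walks $S^1,S^2,S^3$ started at $0$,
\[
\bP\big(S^1(0,t]\cap(S^2[0,t]\cup S^3[0,t])=\emptyset,\ 0\notin S^3(0,t]\big)=\frac{\pi^2}{8\log t}\big(1+O((\log t)^{-c})\big).
\]
\end{thm}

\begin{lemma}\label{lem:means}
Let $\Lambda(t)=\log t$ if $d=4$, and $\Lambda(t)=t$ if $d\ge5$. For $t\ge3$,
\[
\bE D_t=f(t)\big(1+O(\Lambda(t)^{-c})\big),\qquad \bE\capa(\cR_t)=g(t)\big(1+O(\Lambda(t)^{-c})\big),
\]
and
\begin{equation}\label{eq:energy}
\bE\sum_{0\le i,j\le t}G(S_i,S_j)\le Ct^2/g(t).
\end{equation}
\end{lemma}

\begin{proof}
We have $\bE G(0,S_j)=\sum_{s\ge j}p_s(0,0)\le C(1+j)^{1-d/2}$, which gives \eqref{eq:energy}.

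Let $d=4$. The local limit theorem gives $\bE G(0,S_j)=4/(\pi^2j)+O(j^{-2})$, so the left side of \eqref{eq:energy} equals $8\pi^{-2}t\log t+O(t)$. The lower bound on $\bE\capa(\cR_t)$ follows from \eqref{eq:var} and Jensen's inequality. For the upper bound, write
\[
\capa(\cR_t)=\sum_{i\le t}\mathbf 1\{S_i\notin S(i,t]\}\,e_{\cR_t}(S_i).
\]
Let $t'=\lceil t/\log^2t\rceil$. For $t'\le i\le t-t'$, the mean of the $i$-th term is at most the probability in Theorem~\ref{thm:SW} at time $t'$. The other terms contribute at most $2t'$.

Let $d\ge5$. Both expectations are subadditive in $t$, so they are at least $\alpha_dt$ and $\gamma_dt$ respectively. It suffices to show that each of them, say $a_t$, satisfies $a_{2t}\ge2a_t-C\sqrt t$. Indeed, summing over $t,2t,4t,\dots$ then gives $a_t/t\le\lim_sa_s/s+Ct^{-1/2}$. For the capacity, \eqref{eq:two} gives
\[
2a_t-a_{2t}\le2\,\bE\sum_{0\le i\le t\le j\le2t}G(S_i,S_j)\le C\sqrt t.
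\]
For the distance, let $T$ be the largest value of $j-i$ with $0\le i\le t\le j\le2t$ and $S_i=S_j$. Then $\bP(T\ge s)\le\sum_{k\ge s}(k+1)p_k(0,0)\le Cs^{-1/2}$, so $\bE T\le C\sqrt t$. A path from $S_0$ to $S_{2t}$ inside $S[0,2t]$ uses only edges of the first half until it first meets $S[t,2t]$. This part of the path has length at least $D_t-T$. The same argument applies from the other end, so $a_{2t}\ge2a_t-2\bE T$.
\end{proof}

\subsection{Scales and blocks}
Let $n$ be the least integer $n\ge3$ with $2ug(n)\ge\ell^{-30}$, and put
\begin{equation}\label{eq:scales}
\delta=2ug(n)\asymp\ell^{-30},\qquad\sigma=\sqrt{\frac n{d\delta}},\qquad\eta=\ell^{-40}.
\end{equation}
We will count $n$ steps as time $\delta$ and measure space in units of $\sigma$. In these units the branching rate and the diffusivity are both equal to one. From \eqref{eq:fg} we get $\log n\sim\log(1/u)$, and hence $c\ell\le\log n\le CN$. We also get
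\begin{equation}\label{eq:N}
u\sigma^{d-2}\asymp N,\qquad un^{d/2-1}=N\ell^{O(1)},\qquad g(n)n^{1-d/2}=N^{-1}\ell^{O(1)},
\end{equation}
and the exact identity
\begin{equation}\label{eq:kappa}
\frac{f(n)}{\sigma\delta}=\frac{\sqrt2\,\kappa_d}{\sqrt u}.
\end{equation}

\begin{definition}
A \emph{block} is a path of $n$ steps. A block $b$ is \emph{regular} if $\diam(b)\le\ell\sqrt n$, $\capa(b)\le(1+\eta)g(n)$, and every vertex of $b$ is at distance at most $(1+\eta)f(n)$, inside $b$, from each endpoint. If $b^-,b,b^+$ are consecutive blocks of a longer path, then $b$ is \emph{short} if the distance inside $b$ between $b\cap b^-$ and $b\cap b^+$ is less than $(1-\eta)f(n)$.
\end{definition}

\begin{lemma}\label{lem:block}
Let $b^-,b,b^+$ be consecutive blocks of a simple random walk. Then
\begin{enumerate}[label=(\alph*)]
\item $\bP(b\text{ is not regular})\le e^{-c\ell^2}$;
\item $\bP(\capa(b)<(1-\eta)g(n))\le5\eta$ and $\bP(b\text{ is short})\le5\eta$;
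\item $\bE\,\nu(\cW_{b^-}\cap\cW_b)\le\eta^2g(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=\lceil\log^{200}n\rceil$. By Lemma~\ref{lem:means}, uniformly in $n/k\le t\le3n$,
\begin{equation}\label{eq:linear}
\bE D_t=(1+o(\eta^2))f(n)\frac tn,\qquad\bE\capa(\cR_t)=(1+o(\eta^2))g(n)\frac tn.
\end{equation}
Together with the equality in \eqref{eq:two}, this gives (c).

Let $D^*$ be the largest distance, inside $b$, from its initial vertex. Cover $b$ by $k$ consecutive pieces of $t=\lceil n/k\rceil$ steps. Then $\capa(b)$ is at most a sum of $k$ independent copies of $\capa(\cR_t)$, and $D^*$ is at most $t$ plus a sum of $k$ independent copies of $D_t$. All summands lie in $[0,t+1]$. By \eqref{eq:linear} and Hoeffding's inequality, each of the bounds
\begin{equation}\label{eq:uppertail}
\capa(b)\le(1+\eta^2)g(n),\qquad D^*\le(1+\eta^2)f(n)
\end{equation}
fails with probability at most $\exp(-c\eta^4k/\log^2n)\le e^{-\log^2n}$. Time reversal and the Gaussian tail of the diameter now give (a).

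Let $D^\circ\le D^*$ be the distance inside $b$ between $b\cap b^-$ and $b\cap b^+$. The triangle inequality and time reversal give $\bE D_{3n}\le\bE D^\circ+2\bE D^*$, so $\bE D^\circ\ge(1-3\eta^2)f(n)$. Let $X$ be either $D^\circ/f(n)$ or $\capa(b)/g(n)$. Then $\bE X\ge1-3\eta^2$ and $X\le n$, so \eqref{eq:uppertail} gives $\bE(1+\eta^2-X)_+\le5\eta^2$. Markov's inequality proves (b).
\end{proof}

\begin{lemma}\label{lem:BM}
For every unit vector $\xi$, the walk $S$ can be coupled with a standard one-dimensional Brownian motion $W$ so that, with probability at least $1-e^{-\ell^6}$,
\[
\big|\sigma^{-1}\langle S_{jn}-S_0,\xi\rangle-W_s\big|\le\ell^{-8}
\]
for all integers $0\le j\le\ell^5/\delta$ and all $s\ge0$ with $|s-j\delta|\le\ell^{-23}$.
\end{lemma}

\begin{proof}
The steps of $\langle S,\xi\rangle$ are symmetric, are bounded by $1$, and have variance $1/d$. By Skorokhod embedding, $\langle S_t-S_0,\xi\rangle=\sigma W(\tau_t/\sigma^2)$, where $\tau_t$ is a sum of $t$ i.i.d.\ variables of mean $1/d$, each dominated by the exit time of Brownian motion from $[-1,1]$. By Bernstein's inequality, outside an event of probability $e^{-n^c}$ we have $|\tau_{jn}-jn/d|\le n^{2/3}$ for all relevant $j$. In that case $|\tau_{jn}/\sigma^2-j\delta|\le\ell^{-23}$. The probability that $W$ oscillates by more than $\ell^{-8}$ on some subinterval of $[0,\ell^5+1]$ of length $2\ell^{-23}$ is at most $\ell^Ce^{-c\ell^7}$.
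\end{proof}

\section{Upper bound on the time constant}\label{sec:upper}

Theorem~\ref{thm:upper} follows from the next two statements. The first produces an almost optimal path between two distant balls. The second is a rough bound, used near the ends of that path and on the event that it does not exist.

\begin{prop}\label{prop:fast}
There is $C<\infty$ such that the following holds with
\[
\overline\rho=\frac{\kappa_d}{\sqrt u}\Big(1+\frac{\pi^2}{2\ell^2}+C\frac{\log\ell}{\ell^3}\Big).
\]
Let $z\in\Z^d$ satisfy $N^{31}\sqrt n\le|z|\le2N^{31}\sqrt n$. With probability at least $1-e^{-\ell^2}$, the graph $\cI^u$ contains a path of length at most $\overline\rho|z|$ from $B(\sqrt n)$ to $B(z,N\sqrt n)$.
\end{prop}

\begin{lemma}\label{lem:rough}
Let $\Delta_r=\max\{d_u(x,y):x,y\in B(r)\}$. If $r\ge N^{11}\sqrt n$, then
\[
(\EE\Delta_r^2)^{1/2}\le Cr^2\log^7r.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper} given Proposition~\ref{prop:fast} and Lemma~\ref{lem:rough}]
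Let $z$ be as in the proposition and let $r=N^{11}\sqrt n$. If the path exists, join its ends to $[0]_u$ and $[z]_u$. If not, use $d_u(0,z)\le\Delta_{|z|}$. By \eqref{eq:rho} and the Cauchy--Schwarz inequality,
\[
\rho_u(z)\le\EE\,d_u(0,z)\le\overline\rho|z|+Cr^2\log^7r+Ce^{-\ell^2/2}|z|^2\log^7|z|.
\]
Since $\sqrt{un}\le N$ and $\log|z|\le CN$, the last two terms are at most $CN^{-1}u^{-1/2}|z|$. So $\rho_u(z)\le(1+C/N)\overline\rho|z|$ for all these $z$. The coordinate directions give $\rho_u\le C\overline\rho|\cdot|$ on $\R^d$. Every $x\in\R^d$ with $|x|=\frac32N^{31}\sqrt n$ is within distance $\sqrt d$ of an admissible $z$, so $\rho_u(x)\le(1+C/N)\overline\rho|x|$. Homogeneity completes the proof.
\end{proof}

\subsection{The exploration}
Let $\lambda=\lambda(d)$ be a large constant, to be fixed in Lemma~\ref{lem:thin}, and put $L=(\ell-\lambda\log\ell)/2$. Let $\omega\in(0,\pi/(2L))$ solve $\omega\tan(\omega L)=1$, so that $\omega=\pi/(2L)+O(\ell^{-2})$. Define $v>0$ by $2/v^2=(1+\omega^2)(1+\ell^{-3})$. Then
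\begin{equation}\label{eq:vup}
\frac{\sqrt2}v=1+\frac{\pi^2}{2\ell^2}+O\Big(\frac{\log\ell}{\ell^3}\Big).
\end{equation}
Let $\phi(y)=\cos(\omega y)\mathbf 1_{|y|\le L}$ and $\psi(y)=e^y\phi(y)$. For $|y|\le L$ we have $c/\ell\le\phi(y)\le1$ and
\begin{equation}\label{eq:eigen}
\int_\R\tfrac12e^{-|y-y'|}\phi(y')\,dy'=\frac{\phi(y)}{1+\omega^2}.
\end{equation}
Indeed, both sides solve $F-F''=\phi$ on $[-L,L]$ with $F'(\pm L)=\mp F(\pm L)$.

Fix $z$ as in Proposition~\ref{prop:fast}. The \emph{score} of a position $x\in\Z^d$ at an integer time $i\ge0$ is
\[
V(x,i)=L+v\Big(\frac{|z|-|z-x|}\sigma-v\delta i\Big).
\]

We reveal the interlacements by \emph{probing} finite sets, each chosen according to what has been revealed so far. Let $A$ be the union of the sets already probed. To probe $K$ is to reveal the number of trajectories in $\cW_K\setminus\cW_A$. Given the past, this number is Poisson with mean $u\nu(\cW_K\setminus\cW_A)$. The trajectories found, listed in random order, are independent with law $\nu_K(\,\cdot\mid\cW_K\setminus\cW_A)$. Later probes concern only trajectories that avoid $K$. So each trajectory found keeps this conditional law until we reveal it.

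Call a block $b$ \emph{fertile}, at a given moment, if it is regular and
\[
\nu(\cW_b\setminus\cW_A)\ge(1-2\eta)g(n).
\]
Probing a fertile block gives a Poisson number of trajectories, with mean between $(1-2\eta)\delta/2$ and $(1+\eta)\delta/2$. The law of each is $\nu_b$ conditioned on an event of probability at least $1-3\eta$.

A \emph{particle} $(w,K,x,i)$ consists of an unrevealed trajectory $w$ found by probing $K$, a position $x\in K$, and a time $i$, with $|V(x,i)|\le L$. Its \emph{weight} is $\psi(V(x,i))$, which lies in $[ce^{-L}/\ell,e^L]$. Let $Z$ be the total weight of the current particles. Put $Z_*=\ell^{10}e^L$ and $m=\lfloor\ell/\delta\rfloor$. Choose a ball $K_0$ centred at $0$ with $u\capa(K_0)\asymp\ell^{12}$. By \eqref{eq:N}, $K_0\subset B(\sqrt n)$.

\begin{algorithm}\label{alg}
Probe $K_0$. Each trajectory found becomes a particle with position $0$ and time $0$. Then repeat the following round.
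\begin{enumerate}
\item While $Z\ge Z_*+e^L$, discard a particle.
\item If no particle is left, stop with \emph{failure}. If some particle has its position in $B(z,N\sqrt n)$, stop with \emph{success}.
\item Remove a particle $(w,K,x,i)$ whose time is smallest, and reveal $w$. Let $X^+$ be $w$ read forwards from its first visit to $K$, and let $X^-$ be $w$ read backwards from its last visit to $K$. Put $b_j^\pm=X^\pm[jn,(j+1)n]$ for $0\le j\le m$. If one of these blocks is not regular, end the round.
\item Examine $b_2^-,\dots,b_m^-,b_2^+,\dots,b_m^+$ in this order. Probe $b_j^\pm$ if it is fertile at that moment and $y_j^\pm:=V(X^\pm_{jn},i+j+1)$ lies in $[-L,L]$. The trajectories found become particles with position $X_{jn}^\pm$ and time $i+j+1$.
\end{enumerate}
\end{algorithm}

We record three consequences of the rules. First, by induction and regularity, the position of a particle with time $i\ge1$ is joined to $K_0$ by a path in $\cI^u$ of length at most $(1+\eta)f(n)i$. Second, since scores are at least $-L$, all times are at most
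\begin{equation}\label{eq:istar}
i_*=\frac{|z|/\sigma+\ell}{v\delta}.
\end{equation}
Third, after step (1) there are at most $C\ell^{11}e^{2L}$ particles. New particles have larger times than the one removed. So for each $i$, at most $C\ell^{11}e^{2L}$ rounds remove a particle with time $i$. In particular the algorithm stops within $N^{33}$ rounds.

\begin{lemma}\label{lem:thin}
If $\lambda$ is large enough, then the probed set $A$ always satisfies $\sup_x\Phi_n(x,A)\le\eta^2$.
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $\lambda$. Label a block probed in step (4) by the time $i+j+1$. At most $C(m+1)\ell^{11}e^{2L}$ probed blocks carry a given label $i'$. By the condition on the score, they all lie in the shell
\[
\big\{x:\ \big|\,|x-z|-|z|+\sigma v\delta i'\,\big|\le2\ell\sigma\big\}.
\]
Apply \eqref{eq:Phi} to each block and sum over the labels. The radii of the shells are equally spaced and $d-2\ge2$, so the sum converges. Including $K_0$ and using \eqref{eq:N}, we obtain
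\[
\Phi_n(x,A)\le\ell^Ce^{2L}g(n)n^{1-d/2}+C\capa(K_0)n^{1-d/2}\le\ell^Ce^{2L}/N=\ell^{C-\lambda}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:step}
Suppose that step (3) removes a particle of score $y$, and let $Y$ be the total weight of the particles created in that round. Conditionally on everything revealed before the round,
\[
\EE Y\ge(1+\tfrac12\ell^{-3})\psi(y),\qquad\EE Y^2\le C\ell^3e^L\psi(y).
\]
\end{lemma}

\begin{proof}
Let $(w,K,x,i)$ be the particle and let $A_0\supset K$ be the set probed before the round. The law of $w$ is $\nu_K$ conditioned on an event $\cE_0$ with $\nu_K(\cE_0)\ge1-3\eta$. Which blocks are probed in step (4) depends only on $w$ and the past. We first study this choice under $\nu_K$, where each of $X^+$ and $X^-$ is a simple random walk. Let $\cE$ be the event that all blocks in step (3) are regular. By Lemma~\ref{lem:block}(a), $\nu_K(\cE)\ge1-\eta$.

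\emph{Fertility.} Let $\cE_j^\pm$ be the event that $\cE_0\cap\cE$ holds and $b_j^\pm$ is fertile when it is examined. We claim that
\begin{equation}\label{eq:fertile}
\nu_K(\cE_j^\pm)\ge1-C\eta,\qquad2\le j\le m.
\end{equation}
Consider $b=b_j^+$. Let $\mathcal G$ be generated by the part of $w$ up to time $(j-1)n$ of $X^+$. Let $\widetilde X^-$ be $w$ read backwards from its last visit to $K$ before time $n$ of $X^+$. Then $\widetilde X^-$ is $\mathcal G$-measurable. By Lemma~\ref{lem:thin}, it equals $X^-$ outside an event of probability $\eta^2$.

Let $A'$ be the union of $A_0$ and the regular blocks among $b_0^+,\dots,b^+_{j-2}$ and among the first $m+1$ blocks of $\widetilde X^-$. This set is $\mathcal G$-measurable, and $\Phi_n(\cdot,A')\le2\eta^2$ by Lemma~\ref{lem:thin}, \eqref{eq:Phi} and \eqref{eq:N}. On $\cE\cap\{\widetilde X^-=X^-\}$, everything probed before $b$ is examined lies in $A'\cup b^+_{j-1}$.

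Write $b=X^+_{jn}+\hat b$. The $\sigma$-field $\mathcal G$, the increment $X^+_{jn}-X^+_{(j-1)n}$ and the path $\hat b$ are independent. Averaging \eqref{eq:two} over the increment gives
\[
E_{\nu_K}\big[\nu(\cW_b\cap\cW_{A'})\mid\mathcal G,\hat b\big]\le2\sum_{x'}e_{\hat b}(x')\,\Phi_n\big(X^+_{(j-1)n}+x',A'\big)\le4\eta^2\capa(\hat b).
\]
With Lemma~\ref{lem:block}(c), the mean of $\nu(\cW_b\cap\cW_{A'\cup b^+_{j-1}})$ is therefore at most $C\eta^2g(n)$. Markov's inequality and Lemma~\ref{lem:block}(b) give \eqref{eq:fertile} for $b_j^+$. For $b_j^-$, reverse time and use the same argument without $\widetilde X^-$, since no block of $X^+$ has yet been probed.

\emph{Scores.} Let $\xi=(z-x)/|z-x|$. We have $|z-x|>N\sqrt n$ and $\diam(K)\le\ell\sqrt n$, and on $\cE$ we have $|X^\pm_{jn}-x|\le\ell^C\sqrt n$. Hence, on $\cE$,
\[
|z-x|-|z-X^\pm_{jn}|=\langle X^\pm_{jn}-X^\pm_0,\xi\rangle+O(\ell\sqrt n),
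\]
and so
\begin{equation}\label{eq:incr}
y_j^\pm-y=v\big(\sigma^{-1}\langle X^\pm_{jn}-X^\pm_0,\xi\rangle-v\delta j\big)+O(\ell^{-14}).
\end{equation}

\emph{Second moment.} For $|a|\le1$ we have $\bE e^{a\langle S_1,\xi\rangle}\le e^{a^2/(2d)+a^4}$. Taking $a=2v/\sigma$ and using \eqref{eq:incr}, we get $E_{\nu_K}[\psi(y_j^\pm)^2;\cE]\le Ce^{2y}$. Given $w$, the probes yield independent Poisson variables with means at most $\delta$. Since $m\delta\le\ell$, the Cauchy--Schwarz inequality gives
\[
\EE[Y^2\mid w]\le C\ell\,\delta\sum_{j,\pm}\psi(y_j^\pm)^2\,\mathbf 1_\cE.
\]
Thus $\EE Y^2\le C\ell^2e^{2y}\le C\ell^3e^L\psi(y)$.

\emph{First moment.} We have
\begin{equation}\label{eq:EY}
\EE Y\ge(1-2\eta)\frac\delta2\sum_\pm\sum_{j=2}^mE_{\nu_K}\big[\psi(y_j^\pm);\cE_j^\pm\big].
\end{equation}
Fix a sign, couple $X^\pm$ with $W$ by Lemma~\ref{lem:BM}, and put $U_s=v(W_s-vs)$. Let $s\in[j\delta,(j+1)\delta]$. By \eqref{eq:fertile} and \eqref{eq:incr}, outside an event of probability $C\eta$, the event $\cE_j^\pm$ holds and $|y_j^\pm-y-U_s|\le\epsilon:=C\ell^{-8}$. In that case
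\[
\psi(y_j^\pm)\ge e^{y+U_s-\epsilon}\phi_\epsilon(y+U_s),\qquad\text{where }\phi_\epsilon(y')=\phi(|y'|+\epsilon).
\]
Since $Ee^{2U_s}=1$, the Cauchy--Schwarz inequality and Girsanov's theorem give
\[
E_{\nu_K}\big[\psi(y_j^\pm);\cE_j^\pm\big]\ge e^{y-\epsilon}\Big(e^{-v^2s/2}E\phi_\epsilon(y+vW_s)-C\sqrt\eta\Big).
\]
Average over $s$ and insert this in \eqref{eq:EY}. The times $s\le2\delta$ and $s\ge\ell$ contribute $O(\delta)$ to the integral below, so
\begin{align*}
e^{-y}\,\EE Y&\ge\int_0^\infty e^{-v^2s/2}E\phi_\epsilon(y+vW_s)\,ds-C\ell^{-8}\\
&=\frac2{v^2}\int_\R\tfrac12e^{-|y-y'|}\phi_\epsilon(y')\,dy'-C\ell^{-8}.
\end{align*}
Since $\int(\phi-\phi_\epsilon)\le2\epsilon$, equation \eqref{eq:eigen} shows that this is at least $(1+\ell^{-3})\phi(y)-C\ell^{-8}$. The lemma follows from $\phi(y)\ge c/\ell$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:fast}}
Let $\theta=\ell^{-7}e^{-L}$, so that $\theta Z_*=\ell^3$. In the setting of Lemma~\ref{lem:step},
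\[
\EE e^{-\theta Y}\le1-\theta\,\EE Y+\tfrac12\theta^2\,\EE Y^2\le1-\theta\psi(y)\le e^{-\theta\psi(y)}.
\]
Steps (3) and (4) replace $Z$ by $Z-\psi(y)+Y$, so they do not increase $\EE e^{-\theta Z}$. If step (1) discards a particle, it leaves $Z\ge Z_*$. So it increases $e^{-\theta Z}$ by at most $e^{-\ell^3}$. Initially there is a Poisson number of particles with mean at least $c\ell^{12}$, each of weight $\psi(L)\ge ce^L/\ell$. Hence initially $\EE e^{-\theta Z}\le e^{-c\ell^4}$.

Failure means that $Z=0$. Its probability is therefore at most
\[
e^{-c\ell^4}+N^{33}e^{-\ell^3}\le e^{-\ell^2}.
\]
On success we have a path from $K_0$ to $B(z,N\sqrt n)$. By \eqref{eq:istar} and \eqref{eq:kappa}, its length is at most
\[
(1+\eta)f(n)i_*\le(1+\ell^{-3})\frac{\sqrt2}v\cdot\frac{\kappa_d|z|}{\sqrt u}.
\]
We conclude by \eqref{eq:vup}.\qed

\subsection{Proof of Lemma~\ref{lem:rough}}
We use the method of R\'ath and Sapozhnikov \cite{RS}, which grows sets of large capacity in a bounded number of generations, and we keep track of the dependence on $u$. Let $t\ge N^{22}n$ be an integer. Then
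\begin{equation}\label{eq:ut}
ut\ge\log^{20}t\quad\text{if }d=4,\qquad ut\ge\sqrt t\quad\text{if }d\ge5.
\end{equation}
Add to $\cI^u$ two independent walks $X,X'$ started at $x,x'\in B(\sqrt t)$. We claim that, with probability at least $1-e^{-c\log^2t}$, the points $x$ and $x'$ are at distance at most $Ct\log^6t$ in the resulting graph.

Let $k=\lceil\log^2t\rceil$ and $\Theta=t^{d/2-1}/g(t)$. Split the interlacements into $k(4d+1)$ independent copies at level $u'=u/(k(4d+1))$. By \eqref{eq:ut}, $u'g(t)$ is large and $(u'g(t))^{2d}\ge\Theta$. We make $k$ trials, each with its own $4d+1$ copies.

In trial $i$, put $A_0=X[(i-1)t,it]$. By \eqref{eq:var} and \eqref{eq:energy}, $\capa(A_0)\ge cg(t)$ with probability at least $1/2$. Given $A_j$ with $\capa(A_j)\ge cg(t)$, put
\[
m_j=\lceil\min\{u'\capa(A_j)/2,\Theta\}\rceil.
\]
With probability at least $1/2$, a new copy has at least $m_j$ trajectories visiting $A_j$. Take $m_j$ of them, and let $A_{j+1}$ be the union of their ranges between $t$ and $2t$ steps after the first visit. The occupation measure of these pieces has mass $m_j(t+1)$. Its expected energy is at most
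\[
Cm_jt^2/g(t)+Cm_j^2t^{3-d/2}\le Cm_jt^2/g(t).
\]
So $\capa(A_{j+1})\ge cm_jg(t)$ with probability at least $1/2$. After $2d$ generations, $\capa(A_{2d})\ge ct^{d/2-1}$ with probability at least $c$. The same construction for $X'$ gives a set $A'_{2d}$. The vertices of these two sets are at graph distance at most $(k+4d)t$ from $x$ and $x'$ respectively.

Let $t'=\lceil t\log^6t\rceil$. Outside an event of probability $e^{-c\log^2t}$, each of the polynomially many walks of at most $2t$ steps used in the $k$ trials has diameter at most $\sqrt t\log t$. In that case all our sets lie in $B(C\sqrt{t'})$. Suppose that $A_{2d}$ and $A'_{2d}$ lie in this ball and have capacity at least $ct^{d/2-1}$. By \eqref{eq:last} and the local limit theorem, a walk started in $A_{2d}$ visits $A'_{2d}$ within $t'$ steps with probability at least $c(t/t')^{d/2-1}$. By \eqref{eq:ut}, the last copy then joins the two sets within $t'$ steps with probability at least $1/2$. So each trial, given the earlier ones, has probability at least $c$ of either joining $x$ to $x'$ or leaving the ball. The claim follows.

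By the Mecke formula and \eqref{eq:occ}, the probability that two distinct trajectories visit points $x,x'\in B(\sqrt t)$ with $d_u(x,x')>Ct\log^6t$ is at most $Ct^de^{-c\log^2t}$. By \eqref{eq:ut}, at least two trajectories visit $B(\sqrt t)$, outside an event of probability $e^{-\log^2t}$. Two points on the same trajectory can then be joined through a point of another one. Thus, with probability at least $1-t^{-5}$, the set $\cI^u\cap B(\sqrt t)$ is nonempty and has $d_u$-diameter at most $t\log^7t$.

If $\cI^u$ meets $B(\sqrt t)$ and $r\le\sqrt t$, then $[x]_u\in B(3\sqrt t)$ for all $x\in B(r)$. Applying the last bound with $t$ and with $9t$ gives $\PP(\Delta_r>Ct\log^7t)\le2t^{-5}$ for all integers $t\ge r^2$. This proves the lemma.\qed

\section{A sharp local lower bound}\label{sec:local}

In this section we bound the length of all paths at the scale
\[
R=\ell^6\sigma.
\]

\begin{prop}\label{prop:local}
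There is $C<\infty$ such that the following holds with
\[
\underline\rho=\frac{\kappa_d}{\sqrt u}\Big(1+\frac{\pi^2}{2\ell^2}-C\frac{\log\ell}{\ell^3}\Big).
\]
With probability at least $1-\ell^{-10d}$, every path in $\cI^u$ that starts in $B(R)$ needs at least $\underline\rho R$ steps to reach Euclidean distance $R$ from its starting point.
\end{prop}

\subsection{The graph of blocks}
Cut each trajectory into blocks along a uniformly chosen residue class of times modulo $n$, independently for different trajectories. Let $\cH$ be the graph whose vertices are these blocks, two of them being adjacent if they share a vertex of $\Z^d$. An edge of $\cH$ is a \emph{jump} unless it joins consecutive blocks of one trajectory.

A \emph{run} is a path made of one or more consecutive blocks of a trajectory, read in one of the two directions. Two runs are \emph{separated} if they lie on different trajectories, or if at least one block lies between them on their common trajectory. The next lemma compares separated runs with independent walks.

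\begin{lemma}\label{lem:moment}
Let $k\le\ell^7$, let $m_1,\dots,m_k\ge1$, and let $F\ge0$ be a function of $k$ paths. Let $S^1,\dots,S^k$ be independent walks from $0$. Then
\[
\EE\sum F(r_1,\dots,r_k)\le\Big(\frac{2(1+\eta)u}n\Big)^k\sum_{x_1,\dots,x_k}\bE F\big(x_1+S^1[0,m_1n],\dots,x_k+S^k[0,m_kn]\big),
\]
where the sum on the left is over pairwise separated runs, with $r_i$ made of $m_i$ blocks.
\end{lemma}

\begin{proof}
There are $2^k$ choices of directions. The measure $\sum_x\bP_x$ on paths of a given length is invariant under reversal, so it suffices to treat runs that are all read forwards.

Partition $\{1,\dots,k\}$ according to the trajectory that carries each run, and order each class by time. By the Mecke formula, the classes contribute a product measure. Within a class, \eqref{eq:occ} and the random cutting show that the first run has intensity $(u/n)\sum_x\bP_x$, and that the trajectory continues as a simple random walk. If one run ends at $y$, then the next one starts at $x$ with total weight
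\[
\sum_{j\ge1}p_{jn}(y,x)\le Cn^{-d/2},
\]
and it is a simple random walk from there. The term $j=0$ is absent because the runs are separated.

So a partition into $s$ ordered classes contributes at most $(u/n)^s(Cn^{-d/2})^{k-s}$ times the sum on the right. Build the partition by inserting the indices one at a time. Each index either starts a new class or takes one of at most $2k$ places in the existing ones. The total factor is thus at most $(u/n+2Ckn^{-d/2})^k$. By \eqref{eq:N}, $2Ckn^{-d/2}\le\eta u/n$.
\end{proof}

\begin{lemma}\label{lem:jump}
There is $C<\infty$ such that every regular block $b$ satisfies
\[
\frac{2(1+\eta)u}n\sum_x\bP_x(S[0,n]\cap b\ne\emptyset)\le q:=(1+C\eta)\delta.
\]
\end{lemma}

\begin{proof}
Denote the sum, which is finite, by $\Sigma$, and let $j=\lceil\eta n\rceil$. A walk that meets $b$ by time $n$ either makes its last visit to $b$ before time $n+j$, or visits $b$ at least $j$ steps after its first visit. For each $t$, the sum of \eqref{eq:last} over $x$ is $\capa(b)$. With \eqref{eq:Phi} this gives
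\[
\Sigma\le(n+j)\capa(b)+C\capa(b)j^{1-d/2}\,\Sigma.
\]
By \eqref{eq:N}, the last coefficient is at most $\eta$. Hence $\Sigma\le(1+C\eta)ng(n)$.
\end{proof}

\subsection{Chains}
A \emph{chain} of length $k$ is an induced path $(b_0,\dots,b_k)$ in $\cH$ whose blocks are regular and meet $B(2R+1)$. Here induced means that $b_i$ and $b_j$ are distinct and not adjacent whenever $|i-j|\ge2$. Let $J\subset\{1,\dots,k\}$ be the set of $i$ such that $\{b_{i-1},b_i\}$ is a jump. Cutting at the jumps splits the chain into $|J|+1$ runs. If a run has only one block, we regard a choice of its direction as part of the chain. Every segment of a chain, with the inherited directions, is a chain.

The runs of a chain are pairwise separated. Otherwise two blocks in different runs would be consecutive on a trajectory. They would be adjacent in $\cH$, hence successive in the chain, and so they would belong to the same run.

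Call the indices in $\{1,\dots,k\}\setminus J$ \emph{free}. These are the indices of the blocks that do not begin a run. Let $\hat S$ be the path from $0$ obtained by concatenating the steps of the blocks with free indices. Put $M=CuR^d/n$ with $C$ large, so that $M\le N\ell^C$ by \eqref{eq:N}. For fixed $k$, a fixed $J$ with $|J|\le\lceil\ell^6\rceil$, and any set $E$ of paths,
\begin{equation}\label{eq:count}
\EE\,\#\{\text{chains with these $k,J$ and with }\hat S\in E\}\le Mq^{|J|}\,\bP\big(S[0,(k-|J|)n]\in E\big).
\end{equation}
To see this, apply Lemma~\ref{lem:moment} and fix the steps of the blocks with free indices. Then integrate over the first blocks of the runs, starting with the last run. The first block of each run other than the initial one must meet the regular block that precedes it, which gives a factor at most $q$ by Lemma~\ref{lem:jump}. The block $b_0$ starts in $B(3R)$, which gives a factor at most $M$.

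Put $k_*=\lfloor\ell^5/\delta\rfloor$. For $k\le k_*$,
\begin{equation}\label{eq:sumJ}
\sum_Jq^{|J|}\le e^{qk}\le Ce^{k\delta}\le Ce^{\ell^5}.
\end{equation}
Call a block \emph{defective} if it is short or if it is incident to a jump of $\cH$.

\begin{lemma}\label{lem:defects}
With probability at least $1-1/N$, all blocks meeting $B(3R)$ are regular, and every chain of length at most $k_*$ has at most $\ell^6$ jumps and at most $\ell^8$ defective blocks.
\end{lemma}

\begin{proof}
Let $j=\lceil\ell^6\rceil$. We exclude five events in turn, each of probability $o(1/N)$.

\emph{Irregular blocks.} By Lemmas~\ref{lem:moment} and \ref{lem:block}(a), the expected number of irregular blocks meeting $B(3R)$ is at most
\[
C\frac un\,\bE\big[(R+\diam\cR_n)^d;\ S[0,n]\text{ is not regular}\big]\le CMe^{-c\ell^2}.
\]

\emph{Large degrees.} Suppose that a block has more than $3\ell$ neighbours in $\cH$. Then we can choose $\lceil\ell\rceil$ of them that are separated from it and from each other. By Lemmas~\ref{lem:moment} and \ref{lem:jump}, the expected number of such regular blocks meeting $B(3R)$ is at most $Mq^{\ell}$.

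\emph{Many jumps.} A chain with more than $\ell^6$ jumps has an initial segment with exactly $j$ jumps. By \eqref{eq:count}, the expected number of such segments of length at most $k_*$ is at most
\[
k_*M(qk_*)^j/j!\le k_*M(C/\ell)^j.
\]

\emph{Many short blocks.} Suppose that a chain of length at most $k_*$ has at most $\ell^6$ jumps and more than $\ell^7$ short blocks. Then there are $j$ indices $i$, at mutual distance at least $3$, such that $b_i$ is short and $i-1,i,i+1$ are free. These conditions concern disjoint parts of $\hat S$. By \eqref{eq:count}, \eqref{eq:sumJ} and Lemma~\ref{lem:block}(b), the expected number of such chains is at most
\[
Ck_*Me^{\ell^5}(5\eta k_*)^j\le Ck_*Me^{\ell^5}(C/\ell)^j.
\]

\emph{Many outside neighbours.} Assume that the first three events do not occur. Suppose that more than $\ell^8/2$ blocks of a chain of length at most $k_*$ are adjacent to blocks outside the chain. These outside blocks meet $B(3R)$, so they have degree at most $3\ell$, and there are at least $\ell^7/6$ of them. At most $2(|J|+1)$ of them fail to be separated from all runs of the chain. So we can choose $j$ of them that are separated from the runs and from each other. Treat these as $j$ further runs in Lemma~\ref{lem:moment}, and integrate over them first. By Lemma~\ref{lem:jump}, each gives a factor at most $q(k_*+1)$. They can be ordered in $j!$ ways. Hence this event has probability at most
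\[
Ck_*Me^{\ell^5}\big(q(k_*+1)\big)^j/j!\le Ck_*Me^{\ell^5}(C/\ell)^j.
\]

Since a chain is induced, a jump incident to one of its blocks either belongs to the chain or leads outside it. So, outside the five events, the number of defective blocks is at most $\ell^7+2\ell^6+\ell^8/2\le\ell^8$.
\end{proof}

Next we bound the displacement of a chain. Let $z_i$ be the last vertex of $b_i$ in the direction of its run. For a large constant $\lambda'=\lambda'(d)$, put $h=\ell+\lambda'\log\ell$. For the rest of this section, define $v>0$ by $2/v^2=1+\pi^2/(h+3)^2$. Then \eqref{eq:vup} holds for this $v$ as well.

\begin{lemma}\label{lem:speed}
If $\lambda'$ is large enough, then with probability at least $1-\ell^{-10d}$ the conclusion of Lemma~\ref{lem:defects} holds and every chain, of any length $k$, satisfies
\[
(1-\ell^{-3})\,|z_k-z_0|\le\sigma(v\delta k+h).
\]
\end{lemma}

\begin{proof}
We work on the event of Lemma~\ref{lem:defects}. Choose a set $\Xi$ of at most $\ell^C$ unit vectors with $\max_{\xi\in\Xi}\langle x,\xi\rangle\ge(1-\ell^{-3})|x|$ for all $x$. For $\xi\in\Xi$ and a chain, put
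\[
V_i=v\big(\sigma^{-1}\langle z_i-z_0,\xi\rangle-v\delta i\big).
\]
Since $v>1$, it suffices to exclude chains with $V_k\ge h$.

Take a shortest such chain. Then $0\le V_i<h$ for all $i<k$, since otherwise an initial or a final segment would be a shorter example. If $k>k_*$, replace the chain by its initial segment of length $k_*$. In either case we obtain a chain of length $k\le k_*$, with at most $\ell^6$ jumps, such that
\begin{equation}\label{eq:barrier}
0\le V_i<h\quad\text{for }i<k,\qquad V_k\ge y,
\end{equation}
where either $y=h$, or $y=0$ and $k=k_*$.

Fix $\xi,k,y,J$, and put $t=k\delta$. Let $j(i)$ be the number of free indices up to $i$. A jump moves $z_i$ by at most $2\ell\sqrt n$, so
\[
V_i=v\big(\sigma^{-1}\langle\hat S_{j(i)n},\xi\rangle-v\delta i\big)+O(\ell^{-8}),\qquad0\le i-j(i)\le\ell^6.
\]
Thus \eqref{eq:barrier} implies a condition on $\hat S$ alone. By Lemma~\ref{lem:BM}, the probability that a simple random walk satisfies this condition is at most $e^{-\ell^6}$ plus
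\[
P\big(v(W_s-vs)\in[-1,h+1]\text{ for all }s\le t,\ \ v(W_t-vt)\ge y-1\big).
\]
Brownian motion stays in an interval of length $a$ up to time $t$ with probability at most $Ce^{-\pi^2t/(2a^2)}$. By Girsanov's theorem and the choice of $v$, the last display is therefore at most
\[
Ce^{-y}\exp\Big(-\frac{v^2t}2\Big(1+\frac{\pi^2}{(h+2)^2}\Big)\Big)\le Ce^{-y-t-ct/\ell^3}.
\]
By \eqref{eq:count} and \eqref{eq:sumJ}, the expected number of chains of length $k$ with at most $\ell^6$ jumps that satisfy \eqref{eq:barrier} is at most
\[
CM\big(e^{-y-ct/\ell^3}+e^{\ell^5-\ell^6}\big).
\]
For $y=h$ this is at most $\ell^{C-\lambda'}$, with $C$ independent of $\lambda'$. For $y=0$ and $k=k_*$ it is at most $CMe^{-c\ell^2}$. Sum over $k\le k_*$ and $\xi\in\Xi$, and take $\lambda'$ large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}
Assume the event of Lemma~\ref{lem:speed}. Let $\Gamma$ be a path in $\cI^u$ that starts in $B(R)$ and is stopped when it first reaches distance at least $R$ from its starting point. Let $T$ be its length. To the $t$-th edge of $\Gamma$ assign a block $\beta_t$ that crosses this edge. Then $\beta_t$ and $\beta_{t+1}$ are equal or adjacent in $\cH$.

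Put $t_0=1$ and $b_0=\beta_1$. As long as $b_i\ne\beta_T$, let $t_{i+1}$ be the last $t$ such that $\beta_t$ is equal or adjacent to $b_i$, and put $b_{i+1}=\beta_{t_{i+1}}$. Then $t_{i+1}>t_i$ and $b_{i+1}\ne b_i$, and no later $b_j$ is equal or adjacent to $b_i$. We obtain a chain $(b_0,\dots,b_k)$ with $b_k=\beta_T$. Since $|z_k-z_0|\ge R-2\ell\sqrt n$, Lemma~\ref{lem:speed} gives
\begin{equation}\label{eq:klarge}
k\ge(1-2\ell^{-3})\frac R{\sigma v\delta}\ge k_*.
\end{equation}

Let $2\le i\le k-1$, and suppose that neither $b_{i-1}$ nor $b_i$ is defective. Then the only neighbours of $b_{i-1}$ in $\cH$ are $b_{i-2}$ and $b_i$, and the only neighbours of $b_i$ are $b_{i-1}$ and $b_{i+1}$. After time $t_{i-1}$ the sequence $(\beta_t)$ never takes the values $b_{i-2}$ or $b_{i-1}$. So it moves from $b_{i-1}$ to $b_i$, stays there for some time, and then moves to $b_{i+1}$. During that time $\Gamma$ travels inside $b_i$ from $b_i\cap b_{i-1}$ to $b_i\cap b_{i+1}$. Since $b_i$ is not short, at least $(1-\eta)f(n)$ edges of $\Gamma$ are assigned to $b_i$.

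By Lemma~\ref{lem:defects}, the number of such $i$ is at least $k-2-2\ell^8(k/k_*+1)\ge(1-\ell^{-3})k$. With \eqref{eq:klarge} and \eqref{eq:kappa}, this gives
\[
T\ge(1-C\ell^{-3})\frac{f(n)R}{\sigma v\delta}=(1-C\ell^{-3})\frac{\sqrt2}v\cdot\frac{\kappa_dR}{\sqrt u}.
\]
We conclude by \eqref{eq:vup}.\qed

\section{Lower bound on the time constant}\label{sec:lower}

We pass from Proposition~\ref{prop:local} to Theorem~\ref{thm:lower} by a renormalization of the kind used in \cite{DRS,HPR}. The ratios of the scales are chosen so that the total relative loss, both in the intensity and in the length, is $O(\ell^{-3})$.

\subsection{Renormalization}
Put $R_0=R$, $u_0=u$ and $\varrho_0=\underline\rho$. For $j\ge0$ define
\[
l_j=2^j\ell^3,\qquad R_{j+1}=l_jR_j,\qquad u_{j+1}=\frac{u_j}{1+1/l_j},\qquad\varrho_{j+1}=\Big(1-\frac{C_0}{l_j}\Big)\varrho_j,
\]
where $C_0=C_0(d)$ is fixed below. The last two sequences decrease to limits satisfying
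\begin{equation}\label{eq:limits}
u_\infty\ge ue^{-2/\ell^3},\qquad\varrho_\infty\ge(1-2C_0\ell^{-3})\,\underline\rho.
\end{equation}
Let $F_j(x)$ be the event that some path of the interlacements graph starts in $B(x,R_j)$ and reaches distance $R_j$ from its starting point in fewer than $\varrho_jR_j$ steps. This event is increasing, and it depends only on the edges in $B(x,2R_j+1)$.

\begin{prop}\label{prop:renorm}
If $C_0$ is large enough, then $P_j:=\PP^{u_j}(F_j(0))\le l_j^{-3d}$ for all $j\ge0$.
\end{prop}

\begin{proof}
The case $j=0$ follows from Proposition~\ref{prop:local}. For the induction step, cover $B(2R_{j+1}+1)$ by at most $Cl_j^d$ balls $B(x,R_j)$ with $x\in\Z^d$. Call a centre $x$ bad if $F_j(x)$ occurs. We claim that on $F_{j+1}(0)$ there are two bad centres at distance more than $10dR_j$.

Suppose not. Then all balls with bad centres lie in a single ball $B^*$ of radius $11dR_j$. Take a path that starts in $B(R_{j+1})$, stopped when it first reaches distance at least $R_{j+1}$ from its starting point. Cut it into pieces as follows. If the current vertex is in $B^*$, advance to the vertex after the last visit to $B^*$; this happens at most once. Otherwise, advance until the distance from the current vertex is at least $R_j$.

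Each completed piece of the second kind has at least $\varrho_jR_j$ steps and displacement at most $R_j+1$. The remaining pieces, at most two, have displacement at most $CR_j$. Since $l_j\le R_j$, there are at least $l_j-C_0$ completed pieces of the second kind, provided $C_0$ is large. So the path has at least $\varrho_{j+1}R_{j+1}$ steps, which proves the claim.

A union bound and Theorem~\ref{thm:PT}, with $\varepsilon=1/l_j$, now give
\[
P_{j+1}\le Cl_j^{2d}\Big(P_j^2+CR_{j+1}^d\exp\big(-c\,l_j^{-2}uR_j^{d-2}\big)\Big).
\]
Put $s_j=R_j/R_0\ge4^j$. By \eqref{eq:N}, $uR_0^{d-2}\ge c\ell^{12}N$. Hence $l_j^{-2}uR_j^{d-2}\ge c\ell^6Ns_j$, while $\log R_{j+1}\le CNs_j$. The second term in the bracket is therefore at most $e^{-Ns_j}\le l_j^{-6d}$. If $P_j\le l_j^{-3d}$, we obtain $P_{j+1}\le Cl_j^{-4d}\le l_{j+1}^{-3d}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}
Let $u'$ be small, and apply the construction above with $u=u'\exp(3/\ell_{u'}^3)$. Then $\ell=\ell_{u'}+o(1)$, so $u'\le u_\infty$ by \eqref{eq:limits}. By monotonicity and Proposition~\ref{prop:renorm}, $\PP^{u'}(F_j(0))\to0$ as $j\to\infty$.

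Fix $x\in\Z^d\setminus\{0\}$ and $\varepsilon>0$, and put $k_j=\lceil(1+\varepsilon)R_j/|x|\rceil$. With probability tending to one, $[0]_{u'}$ lies in $B(R_j)$ and is at distance at least $R_j$ from $[k_jx]_{u'}$. If, in addition, $F_j(0)$ fails, then $d_{u'}(0,k_jx)\ge\varrho_\infty R_j$. By \eqref{eq:rho}, it follows that $\rho_{u'}(x)\ge\varrho_\infty|x|/(1+\varepsilon)$.

Let $\varepsilon\to0$. By homogeneity and continuity, $\rho_{u'}\ge\varrho_\infty|\cdot|$ on $\R^d$. Finally, \eqref{eq:limits} and the choice of $u$ give
\[
\varrho_\infty\ge\frac{\kappa_d}{\sqrt{u'}}\Big(1+\frac{\pi^2}{2\ell_{u'}^2}-C\frac{\log\ell_{u'}}{\ell_{u'}^3}\Big),
\]
which is the required bound.\qed

\end{document}
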